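\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Hy}{{\mathbb H}^2}
\newcommand{\HH}{{\mathcal H}^1}
\newcommand{\G}{{\mathcal G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{{\rm area}}
\newcommand{\dias}{{\rm dias}}
\newcommand{\scg}{{\rm scg}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Nearly optimal diastolic inequalities on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

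\begin{document}

\begin{abstract}
We show that the diastole of a closed Riemannian surface of genus~$g$ is at most $4.41\sqrt{(g+1)\,\area}$. The optimal constant in this inequality turns out to be that of the two-sphere, which is at least~$1.86$. For orientable surfaces of large genus, we lower the constant to $\sqrt{\pi/8}+o(1)\approx 0.63$ and show that it cannot be less than~$0.37$. We deduce new upper bounds on the length of the shortest closed geodesic of a two-sphere and on the Cheeger constant of hyperbolic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of G.~D.~Birkhoff, closed geodesics on a Riemannian two-sphere~$M$ have been constructed by minimax arguments. C.~Croke~\cite{Cr} discovered that the length $\scg(M)$ of the shortest one is controlled by the area alone. The best estimate known to us, due to R.~Rotman~\cite{Ro}, is
\begin{equation}\label{eq:rot}
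\scg(M)\le 4\sqrt2\,\sqrt{\area(M)}.
\end{equation}
According to a conjecture of E.~Calabi and C.~Croke, the optimal constant is $12^{1/4}=1.86\ldots$, the value given by the double of a flat equilateral triangle.

The minimax value behind such estimates makes sense on every closed connected surface~$M$. Put $\kk=\Z$ if $M$ is orientable and $\kk=\Z/2\Z$ if it is not. By F.~Almgren~\cite{Al}, the space $\mathcal Z_1(M;\kk)$ of flat one-cycles has fundamental group $H_2(M;\kk)\simeq\kk$. The \emph{diastole} is
$$
\dias(M)=\inf_{(z_t)}\ \sup_{0\le t\le1}\mathbf M(z_t),
$$
where $(z_t)$ ranges over the loops based at the null cycle which generate this group, and $\mathbf M$ is the mass. It satisfies $\scg(M)\le\dias(M)$, \emph{cf.}~\cite{Pi}, \cite{CC} and \cite[\S1]{BS}. F.~Balacheff and S.~Sabourau~\cite{BS} proved that
\begin{equation}\label{eq:BS}
\dias(M)\le C\sqrt{g+1}\,\sqrt{\area(M)}
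\end{equation}
for every closed surface of genus~$g$, with $C=10^8$, and that the order~$\sqrt g$ is correct. Y.~Liokumovich obtained $C=52$ for the two-sphere~\cite{Li1} and $C=1600$ in general~\cite{Li2}. P.~Glynn-Adey and Y.~Liokumovich~\cite{GL} obtained $C=220$ for orientable surfaces. See also~\cite{Ba2} for the related problem of mapping a two-sphere to a tree with short fibers.

\medskip

In this article, we determine the constant in~\eqref{eq:BS} within a factor~$2.4$, and within a factor~$1.7$ for orientable surfaces of large genus. The genus of a nonorientable surface is its number of cross-caps. Set
$$
d=\Big\lfloor\frac{g+3}{2}\Big\rfloor\ \text{ if $M$ is orientable},\qquad
d=2\Big\lfloor\frac{g+1}{2}\Big\rfloor\ \text{ otherwise}.
$$
In both cases $d\le g+1$.

\begin{theorem}\label{theo:A}
Every closed Riemannian surface $M$ satisfies
$$
\dias(M)\le 4.41\,\sqrt{d}\,\sqrt{\area(M)}.
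$$
In particular, the inequality~\eqref{eq:BS} holds with $C=4.41$.
\end{theorem}

This constant is less than $4\sqrt2=5.65\ldots$, so the theorem also improves~\eqref{eq:rot}.

\begin{corollary}\label{cor:A}
Every Riemannian two-sphere $M$ has a nontrivial closed geodesic of length at most $4.41\sqrt{\area(M)}$. Every closed Riemannian surface $M$ can be divided into two domains of equal area, possibly disconnected, by a one-cycle of length at most $4.41\sqrt{d\,\area(M)}$.
\end{corollary}

Let $C_0$ be the supremum of $\dias/\sqrt{\area}$ over the Riemannian two-spheres. Smoothing the Calabi--Croke sphere gives $C_0\ge12^{1/4}$, \emph{cf.}~\cite{Ba1}. The next result shows that genus zero is the worst case.

\begin{theorem}\label{theo:B}
Every closed Riemannian surface satisfies $\dias(M)\le C_0\sqrt{d\,\area(M)}$. Hence the optimal constant in~\eqref{eq:BS} is equal to~$C_0$, and $1.86<C_0\le4.41$.
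\end{theorem}

Much more is true when the Euler characteristic $\chi$ is very negative.

\begin{theorem}\label{theo:C}
There is a constant $c$ such that every closed Riemannian surface $M$ with $\chi\le-2$ satisfies
\begin{equation}\label{eq:C}
\dias(M)\le\Big(1+\frac{c}{\log^2|\chi|}\Big)\frac{\sqrt{\pi|\chi|}}{4}\,\sqrt{\area(M)}.
\end{equation}
Conversely, for every large enough~$g$, some closed orientable hyperbolic surface $M$ of genus~$g$ satisfies $\dias(M)\ge0.37\sqrt{g\,\area(M)}$.
\end{theorem}

For orientable surfaces, the bound~\eqref{eq:C} reads $(\sqrt{\pi/8}+o(1))\sqrt{g\,\area(M)}$, where $\sqrt{\pi/8}=0.626\ldots$ It has the following consequence for the Cheeger constant $h(M)$. T.~Budzinski, N.~Curien and B.~Petri~\cite{BCP} had obtained $2/\pi=0.636\ldots$ in place of $1/(2\sqrt2)=0.353\ldots$

\begin{corollary}\label{cor:C}
Closed hyperbolic surfaces of genus $g$ satisfy $h(M)\le\frac1{2\sqrt2}+O(\log^{-2}g)$.
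\end{corollary}

We do not determine the optimal constants. The natural candidate in~\eqref{eq:BS} is $C=12^{1/4}$. Theorem~\ref{theo:C} proves the inequality with this constant for all but finitely many topological types. By Theorem~\ref{theo:B}, it holds for all surfaces if and only if it holds for the two-sphere. That case is a question raised in~\cite{Ba1}, and a positive answer would imply the Calabi--Croke conjecture. We leave it open.

\medskip

The proof of Theorem~\ref{theo:A} follows the general plan of \cite{BS}, \cite{Li1} and~\cite{GL}: cut the surface along a short cycle and iterate. We sharpen both steps. After the preliminaries of Sections~\ref{sec:dias} and~\ref{sec:conf}, we cut an arbitrary domain in Section~\ref{sec:ch} along a random great circle in a suitable conformal position. The resulting isoperimetric constant is within $7\%$ of that of the round sphere. In Section~\ref{sec:sweep}, we observe that the two pieces of a cut can be swept in either order, and that an exact identity relates the two choices. With the right induction hypothesis, the whole iteration then costs only a factor $4-2\sqrt2=1.17\ldots$ Theorems~\ref{theo:A} and~\ref{theo:B} follow in Section~\ref{sec:proof}. In Section~\ref{sec:genus}, we slice a surface of large genus by the level sets of a Gaussian random function and apply Section~\ref{sec:sweep} between the slices. The lower bound of Theorem~\ref{theo:C} is proved in Section~\ref{sec:low}.

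\section{The diastole and sets of finite perimeter}\label{sec:dias}

We use the standard theory of sets of finite perimeter, \emph{cf.}~\cite{AFP}. Write $|A|$ for the area of $A\subset M$ and $P(A)=\HH(\partial^*A)$ for its perimeter. Here $\partial^*A$ is the set of points where $A$ has neither density~$0$ nor density~$1$. The perimeter is the mass of the boundary of the two-chain~$A$, and it is lower semicontinuous for the distance $|A\triangle A'|$.

A \emph{path} is a family $(A_t)$ of sets of finite perimeter which is continuous for this distance. Its \emph{height} is $\sup_tP(A_t)$.

\begin{lemma}\label{lem:path}
The diastole of $M$ is the infimum of the heights of the paths from $\emptyset$ to~$M$.
\end{lemma}

\begin{proof}
Almgren's isomorphism sends a loop $(z_t)$ to the sum of the small two-chains filling the cycles $z_{t_{i+1}}-z_{t_i}$, for a fine subdivision $(t_i)$. If $(A_t)$ is a path from $\emptyset$ to~$M$, then $z_t=\partial A_t$ is continuous in the flat norm and this sum is~$[M]$.

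Conversely, let $(z_t)$ be a generator of bounded mass. The partial sums of the small fillings are two-chains $u_t$, continuous in mass, with $\partial u_t=z_t$, $u_0=0$ and $u_1=\pm[M]$. If $\kk=\Z/2\Z$, they form a path. If $\kk=\Z$, they are integer-valued functions of bounded variation, and we may assume that $u_1=1$. Then $A_t=\{u_t\ge1\}$ is a path, and $P(A_t)\le\mathbf M(z_t)$ by the coarea formula.
\end{proof}

A \emph{cut} of a set $\Omega$ of finite perimeter is a partition $\Omega=B\sqcup B'$ into two sets of finite perimeter. Its \emph{length} is $\ell=\HH(\partial^*B\cap\partial^*B')$. We always represent $\Omega$ by the set of its points of density one. If $H$ has finite perimeter, the cut $(\Omega\cap H,\Omega\setminus H)$ then satisfies
\begin{equation}\label{eq:cut}
\ell\le\HH(\Omega\cap\partial H),
\end{equation}
because both pieces have density $\frac12$ at $\HH$-almost every point of their interface.

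\begin{lemma}\label{lem:id}
Let $X\subset Y$ be sets of finite perimeter and $(B,B')$ be a cut of $Y\setminus X$ of length~$\ell$. Then
$$
P(X\cup B)+P(X\cup B')=P(X)+P(Y)+2\ell.
$$
\end{lemma}

\begin{proof}
Consider the partition of $M$ into $X$, $B$, $B'$ and $M\setminus Y$. The perimeter of a union of pieces is the total length of the interfaces between these pieces and the remaining ones, \emph{cf.}~\cite[Theorem~4.17]{AFP}. On each side of the formula, the interface between $B$ and $B'$ and the interface between $X$ and $M\setminus Y$ are counted twice. The four other interfaces are counted once.
\end{proof}

\begin{definition}
Let $K,\eta>0$. A set $\Omega$ of finite perimeter and positive area has property $I(K,\eta)$ if it has a cut $(B,B')$ such that
$$
\ell\le K\,\frac{\min\{|B|,|B'|\}}{\sqrt{|\Omega|}}\qquad\text{and}\qquad\min\{|B|,|B'|\}\ge\eta\,|\Omega|.
$$
\end{definition}

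\section{From Riemannian surfaces to the round sphere}\label{sec:conf}

We use conformal maps to the unit sphere $S^2$, as in the eigenvalue estimates of \cite{YY} and~\cite{Ka}. They were applied to the diastole in~\cite{GL}.

If $M$ is orientable, there is a nonconstant holomorphic map $\varphi:M\to S^2$ of degree at most~$d$, by the Brill--Noether existence theorem~\cite[p.~261]{GH}. Let $Z$ be the set of its critical values.

If $M$ is nonorientable, its orientable double cover $\widetilde M$ has genus $g-1$ and an antiholomorphic deck involution~$\tau$. Choose a $\tau$-invariant effective divisor of degree~$d$, which is possible since $d$ is even. By the Riemann--Roch theorem, the meromorphic functions with poles bounded by this divisor form a space of dimension at least $d-g+2\ge2$. This space is spanned by the fixed points of the antilinear involution $\psi\mapsto\overline{\psi\circ\tau}$. So there is a nonconstant holomorphic map $\psi:\widetilde M\to S^2$ of degree at most~$d$ with $\psi\circ\tau=\bar\psi$. Let $Z$ be the set of its critical values. Composing $\psi$ with the folding of $S^2$ along the equator $\R\cup\{\infty\}$ gives a $\tau$-invariant map, hence a map $\varphi:M\to S^2$.

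In both cases, every point has at most $d$ preimages under~$\varphi$. Away from $\varphi^{-1}(Z)$, the map $\varphi$ is locally a conformal diffeomorphism, possibly followed by the folding. Let $|d\varphi|$ be its conformal factor. For a Borel set $\Omega\subset M$ and $y\in S^2\setminus Z$, define
$$
\rho_\Omega(y)=\sum_{x\in\Omega\cap\varphi^{-1}(y)}|d\varphi(x)|^{-2}.
$$
This is the density of the image under $\varphi$ of the area measure of~$\Omega$. For every rectifiable set $\gamma\subset S^2$, the area formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:push}
\HH\big(\Omega\cap\varphi^{-1}(\gamma)\big)=\int_\gamma\ \sum_{x\in\Omega\cap\varphi^{-1}(y)}|d\varphi(x)|^{-1}\,d\HH(y)\le\sqrt d\int_\gamma\sqrt{\rho_\Omega}\,d\HH.
\end{equation}
These facts remain true when $\varphi$ is followed by a M\"obius transformation.

\section{Upper bounds on the Cheeger constant of a domain}\label{sec:ch}

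Throughout the article, $\kappa=1.061$.

\begin{proposition}\label{prop:ch}
Every set $\Omega\subset M$ of finite perimeter and positive area has property $I(2\kappa\sqrt{\pi d},10^{-4})$.
\end{proposition}

\begin{remark}
In particular, $h(M)\sqrt{\area(M)}\le1.061\cdot2\sqrt\pi$ on every two-sphere. The value for the round sphere is $2\sqrt\pi$, and the bound in~\cite[\S4]{BS} is $\sqrt{32\pi}$.
\end{remark}

We combine J.~Hersch's normalization~\cite{He} with a cut by a random hyperplane, as in M.~Goemans and D.~Williamson~\cite{GW}. The additional point is that a measure which is badly bisected by great circles is far from uniform, and this makes the great circles short. Let $\sigma$ be the uniform probability measure on $S^2\subset\R^3$.

\begin{lemma}\label{lem:sphere}
Let $f\ge0$ be a function on $S^2$ with $\int f^2\,d\sigma=1$ and $\int x\,f(x)^2\,d\sigma(x)=0$. Define $s(v)=\int\sign(v\cdot x)f(x)^2\,d\sigma(x)$ for $v\in S^2$. Then
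$$
\int f\,d\sigma+\kappa\int|s|\,d\sigma\le1.0607.
$$
\end{lemma}

\begin{proof}
Let $k(t)=\sign(t)-\frac32t$ and
$$
w(x)=\int k(v\cdot x)\,\sign(s(v))\,d\sigma(v).
$$
The function $w$ is odd. Since $f^2\sigma$ has its center of mass at the origin, we have $s(v)=\int k(v\cdot x)f(x)^2\,d\sigma(x)$. Hence $\int|s|\,d\sigma=\int wf^2\,d\sigma$.

As $v\cdot x$ is uniformly distributed in $[-1,1]$, we have
$$
|w|\le\int_0^1\big|1-\tfrac32t\big|\,dt=\tfrac5{12}.
$$
By the Funk--Hecke formula, the operator with kernel $k(v\cdot x)$ multiplies the spherical harmonics of degree $l$ by $\frac12\int_{-1}^1kP_l$, where $P_l$ is the Legendre polynomial. This multiplier vanishes when $l$ is even and when $l=1$. For odd $l\ge3$, it is equal to $\int_0^1P_l=P_{l-1}(0)/(l+1)$, which has absolute value at most~$\frac18$. Therefore $\int w^2\,d\sigma\le\frac1{64}$.

Let $\lambda=0.61$, so that $\lambda>5\kappa/12$. Pointwise, $f-(\lambda-\kappa w)f^2\le\frac1{4(\lambda-\kappa w)}$. Integrating and using that $w$ is odd, we obtain
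\begin{align*}
\int f\,d\sigma+\kappa\int wf^2\,d\sigma
&\le\lambda+\int\frac{\lambda\,d\sigma}{4(\lambda^2-\kappa^2w^2)}
=\lambda+\frac1{4\lambda}+\int\frac{\kappa^2w^2\,d\sigma}{4\lambda(\lambda^2-\kappa^2w^2)}\\
&\le\lambda+\frac1{4\lambda}+\frac{\kappa^2}{256\,\lambda\,\big(\lambda^2-(5\kappa/12)^2\big)}.
\end{align*}
The last sum is less than $0.61+0.40984+0.04081<1.0607$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ch}]
Let $a=|\Omega|$. Hersch's lemma~\cite{He} states that a finite measure without atoms on $S^2$ can be moved by a M\"obius transformation so that its center of mass is the origin. After composing $\varphi$ with such a transformation, the function $f=\sqrt{4\pi\rho_\Omega/a}$ satisfies the hypotheses of Lemma~\ref{lem:sphere}.

For $v\in S^2$, let $\gamma_v$ be the great circle orthogonal to~$v$ and $H_v=\varphi^{-1}(\{x\cdot v>0\})$. For almost every~$v$, the circle $\gamma_v$ avoids the finitely many singular values of~$\varphi$, and $H_v$ has finite perimeter. The smaller piece of the cut $(\Omega\cap H_v,\Omega\setminus H_v)$ has area $m(v)\,a$, where $m=\frac12(1-|s|)$. By \eqref{eq:cut} and~\eqref{eq:push}, the length of this cut is at most $L(v)=\sqrt d\int_{\gamma_v}\sqrt{\rho_\Omega}\,d\HH$. Now
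$$
\int L\,d\sigma=2\pi\sqrt d\int\sqrt{\rho_\Omega}\,d\sigma=\sqrt{\pi da}\int f\,d\sigma.
$$
Lemma~\ref{lem:sphere} thus gives
$$
\int\Big(2\kappa\,m-\frac{L}{\sqrt{\pi da}}\Big)d\sigma\ge\kappa-1.0607=3\cdot10^{-4}.
$$
So the integrand is at least $3\cdot10^{-4}$ on a set of positive measure. For $v$ in this set, $L(v)\le2\kappa\sqrt{\pi da}\,m(v)$ and $m(v)>10^{-4}$.
\end{proof}

\section{From isoperimetric inequalities to sweepouts}\label{sec:sweep}

\begin{proposition}\label{prop:sweep}
Let $X\subset Y$ be sets of finite perimeter with $|Y\setminus X|>0$. Suppose that every subset of $Y\setminus X$ of finite perimeter and positive area has property $I(K,\eta)$. Then $X$ and $Y$ are joined by a path of height at most
$$
\max\{P(X),P(Y)\}+(4-2\sqrt2)\,K\sqrt{|Y\setminus X|}.
$$
\end{proposition}

The induction rests on an elementary inequality. Let $\theta=1/(2-\sqrt2)=1+1/\sqrt2$. For $u,m\in(0,1)$, define
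$$
R_u(m)=\frac{\sqrt m}{1-u\sqrt m},\qquad\text{so that}\qquad u+\frac1{R_u(m)}=\frac1{\sqrt m}.
$$

\begin{lemma}\label{lem:ineq}
If $u,v,m\in(0,1)$ and $u+v=1$, then
$$
\max\{R_u(m),R_v(1-m)\}+\max\{R_u(1-m),R_v(m)\}\le\frac1u+\frac1v-2\theta\min\{m,1-m\}.
$$
\end{lemma}

\begin{proof}
We may assume that $m\ge\frac12$. Since $R_u$ and $R_v$ are increasing and $u,v$ play symmetric roles, it is enough to bound the two sums $R_u(m)+R_v(m)$ and $R_u(m)+R_u(1-m)$ by the right-hand side.

For the first sum, let $x=\sqrt m$. We have $uv\le\frac14$, $(1-ux)(1-vx)\le(1-\frac x2)^2$ and $(1+x)(1-\frac x2)\le\frac98$. By the inequality of arithmetic and geometric means,
\begin{align*}
\Big(\frac1v-R_u(m)\Big)+\Big(\frac1u-R_v(m)\Big)&=\frac{1-x}{v(1-ux)}+\frac{1-x}{u(1-vx)}\\
&\ge\frac{4(1-x)}{1-\frac x2}\ge\frac{32}9(1-m)\ge2\theta(1-m).
\end{align*}

For the second sum, expand
$$
S(m):=R_u(m)+R_u(1-m)=\sqrt m+\sqrt{1-m}+\sum_{k\ge1}u^k\Big(m^{\frac{k+1}2}+(1-m)^{\frac{k+1}2}\Big).
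$$
The first two terms add up to at most~$\sqrt2$. The series is a convex function of~$m$, equal to $S(\frac12)-\sqrt2$ at $m=\frac12$ and to $\frac1v-1$ at $m=1$. Writing $t=2m-1$, we deduce that
$$
S(m)\le(1-t)S(\tfrac12)+t\Big(\frac1v+\sqrt2-1\Big)\le(1-t)S(\tfrac12)+t\Big(\frac1u+\frac1v\Big).
$$
Since $1-t=2(1-m)$, it remains to see that $\frac1u+\frac1v-S(\frac12)\ge\theta$. This follows from $S(\frac12)=2/(\sqrt2-u)$ and the identity
\[
\frac1u+\frac1{1-u}-\frac2{\sqrt2-u}-\theta=\frac{\theta\,(u-2+\sqrt2)^2(1+\sqrt2-u)}{u(1-u)(\sqrt2-u)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sweep}]
Let $W$ be the bound in the statement. Consider sets of finite perimeter $X\subset A\subset A'\subset Y$ with $|A'\setminus A|>0$. Call the pair $(A,A')$ \emph{admissible} if both perimeters are less than~$W$ and
$$
\frac1{W-P(A)}+\frac1{W-P(A')}\le\frac{\theta}{K\sqrt{|A'\setminus A|}}.
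$$
The pair $(X,Y)$ is admissible because $2/\theta=4-2\sqrt2$.

Let $(A,A')$ be admissible and $a=|A'\setminus A|$. We claim that there is a set $A''$ such that $(A,A'')$ and $(A'',A')$ are admissible, with differences of area at most $(1-\eta)a$. Rescale the metric and $W$ so that $K\sqrt a=\theta$. There are $u,v>0$ with
$$
u+v=1,\qquad W-P(A)\ge\frac1u,\qquad W-P(A')\ge\frac1v.
$$
Property $I(K,\eta)$ gives a cut $(B,B')$ of $A'\setminus A$ with $|B|=ma$, $\eta\le m\le1-\eta$ and $\ell\le\theta\min\{m,1-m\}$. Put $r=W-P(A\cup B)$ and $r'=W-P(A\cup B')$. By Lemma~\ref{lem:id},
$$
r+r'\ge\frac1u+\frac1v-2\theta\min\{m,1-m\}.
$$
By Lemma~\ref{lem:ineq}, after exchanging $B$ and $B'$ if necessary, we have $r\ge\max\{R_u(m),R_v(1-m)\}$. Thus $r>0$ and
$$
u+\frac1r\le\frac1{\sqrt m},\qquad v+\frac1r\le\frac1{\sqrt{1-m}}.
$$
So $A''=A\cup B$ satisfies the claim.

Applying the claim repeatedly yields a nested family of sets of perimeter less than~$W$, whose areas are dense in $[|X|,|Y|]$. Parametrized by area, it satisfies $|A_s\triangle A_t|=|s-t|$, so it extends continuously to the whole interval. By lower semicontinuity, the extension has height at most~$W$.
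\end{proof}

\section{Proof of the diastolic inequality}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{theo:A} and Corollary~\ref{cor:A}]
By Propositions~\ref{prop:ch} and~\ref{prop:sweep}, there is a path from $\emptyset$ to $M$ of height at most
$$
(4-2\sqrt2)\cdot2\kappa\sqrt{\pi d}\,\sqrt{|M|}<4.407\sqrt{d\,|M|}.
$$
The theorem follows from Lemma~\ref{lem:path}. The first part of the corollary follows from $\scg\le\dias$. For the second part, take a set of area $\frac12|M|$ in this path and approximate it, in area and perimeter, by smooth domains of the same area.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
Let $\varphi$ and $Z$ be as in Section~\ref{sec:conf}. Let $D$ be the open $\eps$-neighborhood of $Z$ in~$S^2$ and $X=\varphi^{-1}(D)$. The local form $z\mapsto z^k$ of a holomorphic map shows that $|X|$ and $\HH(\partial X)$ tend to zero with~$\eps$. By Propositions~\ref{prop:ch} and~\ref{prop:sweep}, we can join $\emptyset$ to $X$ by a path whose height tends to zero with~$\eps$.

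On $S^2\setminus D$, the density $\rho_M$ is bounded, and it is continuous off the equator. So there is a smooth positive function $\rho$ on $S^2$, of integral at most $|M|+\eps$, with $\rho\ge\rho_M$ outside~$D$. Multiply the round metric by~$\rho$. For this new metric, Lemma~\ref{lem:path} provides a path $(E_t)$ from $\emptyset$ to $S^2$ of height at most $C_0\sqrt{|M|+\eps}+\eps$.

The sets $A_t=X\cup\varphi^{-1}(E_t)$ go from $X$ to~$M$, and they vary continuously because $\rho_M$ is integrable. If $E_t$ has density $0$ or $1$ at a point $y\notin Z$, the same is true of $\varphi^{-1}(E_t)$ at each preimage of~$y$, including at the folds. Hence
$$
\partial^*A_t\subset\partial X\cup\varphi^{-1}(\partial^*E_t\setminus D).
$$
By~\eqref{eq:push} and Federer's criterion, $A_t$ has finite perimeter and
$$
P(A_t)\le\HH(\partial X)+\sqrt d\,\big(C_0\sqrt{|M|+\eps}+\eps\big).
$$
Concatenating the two paths and letting $\eps\to0$ gives the first assertion. The second one follows from $d\le g+1$ and Theorem~\ref{theo:A}.
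\end{proof}

\section{The diastolic inequality in large genus}\label{sec:genus}

Suppose that $\chi<0$ and write the metric of $M$ as $f^2\G_0$, where $\G_0$ is hyperbolic. The subscript~$0$ refers to~$\G_0$, and all the balls in this section are hyperbolic. Set $V=|M|_0=2\pi|\chi|$.

The first lemma is a form of the isoperimetric inequality of~\cite[\S3]{GL}, which is based on an idea of B.~Colbois and D.~Maerten~\cite{CM}. We include the short proof.

\begin{lemma}\label{lem:CM}
There are universal constants $c_1,\eta_1>0$ such that every set $\Omega\subset M$ of finite perimeter and positive area has property $I(c_1\sqrt{1+|\Omega|_0},\eta_1)$.
\end{lemma}

\begin{proof}
Fix $N$ such that, for all $r\le1$, a ball of radius $2r$ in $\Hy$ can be covered by $N$ balls of radius~$r$. The same then holds in~$M$. Let $a=|\Omega|$ and $\mu(E)=|E\cap\Omega|$. We first find a set $S$ and a number $r\in(0,1]$ such that the $r$-neighborhood $S^r$ of $S$ satisfies
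\begin{equation}\label{eq:S}
\mu(S)\ge\frac a{4N},\qquad\mu(S^r)\le\frac a2,\qquad|\Omega\cap S^r|_0\le18r^2(1+|\Omega|_0).
\end{equation}
If some unit ball has $\mu$-measure at least $a/4N$, choose $r\le1$ with $\max_x\mu(B(x,r))=a/4N$ and let $S$ be a ball achieving this maximum. Then $\mu(S^r)\le a/4$ and $|S^r|_0\le2\pi(\cosh2r-1)\le18r^2$. Otherwise, take $r=1$ and let $S$ be a union of $j$ unit balls with $\mu(S)\ge a/4N$, where $j$ is as small as possible. Every union of $j$ unit balls has measure less than $a/2N$, and $S^r$ is covered by $N$ such unions. This proves~\eqref{eq:S}.

Let $\delta$ be the hyperbolic distance to~$S$. The coarea formula gives
$$
\int_0^r\HH(\Omega\cap\{\delta=t\})\,dt\le\int_{\Omega\cap S^r}f\,dA_0\le\sqrt{a\,|\Omega\cap S^r|_0}.
$$
So, for some $t\in(0,r)$, the set $\{\delta<t\}$ defines a cut of $\Omega$ of length at most $\sqrt{18(1+|\Omega|_0)a}$. Both pieces have area at least $a/4N$. Take $\eta_1=1/4N$ and $c_1=4N\sqrt{18}$.
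\end{proof}

\begin{lemma}\label{lem:part}
For $R>0$, let $\lambda=\frac14+\frac{\pi^2}{R^2}$. There are finitely many Lipschitz functions $\psi_i$ on~$M$, with supports of hyperbolic diameter at most $2R+3$, such that $\sum\psi_i^2=1$ and $\sum|\nabla\psi_i|_0^2\le\lambda$ almost everywhere.
\end{lemma}

\begin{proof}
Let $G(r)=\sin(\pi(r-1)/R)$ on $[1,R+1]$ and $G=0$ elsewhere. Put $F=G/\sqrt{\sinh}$. An integration by parts gives
$$
\int F'(r)^2\sinh r\,dr=\int\Big(G'^2+\Big(\frac14-\frac1{4\sinh^2r}\Big)G^2\Big)dr\le\lambda\int F(r)^2\sinh r\,dr.
$$
Normalize $F$ so that the radial function it defines on $\Hy$ has $L^2$-norm~$1$. Partition $M$ into finitely many Borel sets of hyperbolic diameter at most~$1$, and let $Q_i$ be their full preimages in the universal cover~$\Hy$. For $x\in M$ with lift~$\tilde x$, define
$$
\psi_i(x)=\Big(\int_{Q_i}F(d_0(\tilde x,y))^2\,dA_0(y)\Big)^{1/2}.
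$$
This does not depend on the lift. The condition on the supports and the relation $\sum\psi_i^2=1$ are immediate. By the triangle inequality in $L^2(Q_i)$, the function $\psi_i$ is Lipschitz and
$$
|\nabla\psi_i(x)|_0^2\le\int_{Q_i}F'(d_0(\tilde x,y))^2\,dA_0(y)
$$
almost everywhere. Summing over $i$ completes the proof.
\end{proof}

Random cuts of hyperbolic surfaces were used in~\cite{BCP}, where they come from Poisson--Voronoi tessellations. We use Gaussian functions instead, as has been done to bisect regular graphs, \emph{cf.}~\cite{Ly}.

\begin{proof}[Proof of the inequality~\eqref{eq:C}]
By Theorem~\ref{theo:A}, we may assume that $V$ is large. Normalize $|M|=\int f^2\,dA_0=1$. Let
$$
R=\tfrac14\log V,\qquad n=\lfloor V^{1/14}\rfloor,\qquad b=\pi e^{2R+3}=\pi e^3\sqrt V.
$$
Every ball of radius $2R+3$ has hyperbolic area at most~$b$. Consider the random Lipschitz function $u=\sum\xi_i\psi_i$, where the $\xi_i$ are independent standard Gaussian variables.

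For almost every~$x$, the variable $u(x)$ is a standard Gaussian. It is independent of $\nabla u(x)$, because $\sum\psi_i\nabla\psi_i=0$. The covariance of $\nabla u(x)$ has eigenvalues $p,q$ with $p+q\le\lambda$. The function $(p,q)\mapsto\E\sqrt{p\xi_1^2+q\xi_2^2}$ is concave, symmetric and increasing, so
$$
\E|\nabla u(x)|_0\le\sqrt{\lambda/2}\ \E\sqrt{\xi_1^2+\xi_2^2}=\tfrac12\sqrt{\pi\lambda}.
$$
Moreover, $(u,\nabla u)(x)$ and $(u,\nabla u)(y)$ are independent when $d_0(x,y)>2R+3$.

For each integer $-n^2\le j<n^2$, let $I_j=[\frac jn,\frac{j+1}n)$ and
$$
L_j=\int_{\{u\in I_j\}}f\,|\nabla u|_0\,dA_0=\int_{I_j}P(\{u<t\})\,dt,\qquad V_j=|\{u\in I_j\}|_0.
$$
The event $u(x)\in I_j$ has probability at most $1/(n\sqrt{2\pi})$, and $\int f\,dA_0\le\sqrt V$. Hence
$$
\E L_j\le\frac1n\sqrt{\frac{\lambda V}8},\qquad\E V_j\le\frac Vn.
$$
By independence at large distance and the inequality $2f(x)f(y)\le f(x)^2+f(y)^2$,
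$$
\Var L_j\le\lambda\iint_{d_0(x,y)\le2R+3}f(x)f(y)\,dA_0\,dA_0\le\lambda b,\qquad\Var V_j\le bV.
$$
Finally, $\E\,|\{|u|\ge n\}|_0\le V/n^2$. By the inequalities of Chebyshev and Markov, the conditions
$$
nL_j\le\Lambda:=\sqrt{\frac{\lambda V}8}+\frac{\sqrt V}n,\qquad V_j\le\frac{2V}n,\qquad|\{|u|\ge n\}|_0\le\frac Vn
$$
hold for all $j$, except with probability at most
$$
2n^2\,(\lambda n^4+n^2)\,\frac bV+\frac1n=O(V^{-1/14}).
$$
Fix a function $u$ satisfying them.

Choose $t_j\in I_j$ such that $X_j=\{u<t_j\}$ has perimeter at most~$\Lambda$. In the chain
$$
\emptyset\subset X_{-n^2}\subset\dots\subset X_{n^2-1}\subset M,
$$
the difference of two consecutive sets has hyperbolic area at most $4V/n$. By Lemma~\ref{lem:CM}, Proposition~\ref{prop:sweep} applies to each difference of positive area, with $K=c_1\sqrt{1+4V/n}$. Concatenating the resulting paths, we obtain
$$
\dias(M)\le\Lambda+2c_1\sqrt{1+4V/n}=\sqrt{\frac V{32}}\,\Big(1+O(\log^{-2}V)\Big).
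$$
This is~\eqref{eq:C}, since $V/32=\pi|\chi|/16$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Every path from $\emptyset$ to $M$ contains a set of area $\frac12|M|$, so $h(M)\le2\,\dias(M)/|M|$. Apply~\eqref{eq:C} with $|M|=2\pi|\chi|$.
\end{proof}

\section{Lower bounds on the diastole in large genus}\label{sec:low}

Following \cite[\S7]{BS}, we bound the diastole from below by the length needed to bisect the area. This length is estimated from the first eigenvalue~$\lambda_1$, in the spirit of P.~Buser's inequality~\cite{Bu}. Define
$$
\Phi_s(r)=\frac1\pi\int_0^\pi(\cosh r+\sinh r\cos t)^{s-\frac12}\,dt.
$$

\begin{proposition}\label{prop:low}
Let $M$ be a closed orientable hyperbolic surface with $\lambda_1(M)\ge\frac14-\eps^2$, where $\eps\ge0$. For every $r>0$,
$$
\dias(M)\ge\frac{\pi}{4r}\big(1-e^{\eps r}\Phi_0(r)\big)\,|M|.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:path}, it is enough to prove this bound for the perimeter of a set $A$ of area $\frac12|M|$. Let $w=1$ on $A$ and $w=-1$ elsewhere. Let $T_rw(x)$ be the mean of $w(\exp_xr\xi)$ over the unit vectors $\xi$ at~$x$.

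By the mean value property, $T_r$ multiplies the eigenfunctions of eigenvalue $\frac14-s^2$ by $\Phi_s(r)$. For the nonconstant ones, $s\in[0,\eps]\cup i\R$, and so $|\Phi_s(r)|\le e^{\eps r}\Phi_0(r)$. Since $w$ has mean zero,
$$
\int w\,T_rw\le e^{\eps r}\Phi_0(r)\,|M|.
$$

The geodesic flow preserves the Liouville measure, and the mean of $|\cos|$ is $2/\pi$. So, for a smooth function~$w'$, the integral over $M$ of the mean of $|w'(\exp_xr\xi)-w'(x)|$ is at most $\frac{2r}\pi\int|\nabla w'|$. By approximation, the same holds for~$w$, whose total variation is $2P(A)$. As $|w(y)-w(x)|=1-w(x)w(y)$, we get
$$
|M|-\int w\,T_rw\le\frac{4r}\pi P(A).
$$
The two estimates together give the result.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theo:C}]
For every $\eps>0$ and every large enough~$g$, there is a closed orientable hyperbolic surface of genus $g$ with $\lambda_1\ge\frac14-\eps^2$. This is proved in \cite{AM} and~\cite{HMT}, and was first obtained along a sequence of genera in~\cite{HM}.

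By Gauss's formula, $1/\Phi_0(r)$ is the arithmetic-geometric mean of $e^{r/2}$ and $e^{-r/2}$. Take $r=4\log3<4.395$. Starting from $(9,\frac19)$, the third geometric mean is $(25\sqrt{41}/27)^{1/2}>2.43$. Hence $\Phi_0(r)<0.4116$ and $\frac\pi{4r}(1-\Phi_0(r))>0.1051$. For small enough~$\eps$, Proposition~\ref{prop:low} and $|M|=4\pi(g-1)$ yield
$$
\dias(M)\ge0.105\,|M|\ge0.372\sqrt{(g-1)\,|M|}.
$$
This is at least $0.37\sqrt{g\,|M|}$ when $g$ is large.
\end{proof}

\end{document}
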